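\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\ep}{\epsilon}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{The discrete series of quantum real semisimple groups}
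\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the regular representation of the $q$-deformation, $0<q<1$, of a real
semisimple Lie group of arbitrary rank with a compact Cartan subgroup. We
determine the joint spectral measure of the Casimir operators on functions of any
given type, and we classify the square integrable irreducible representations.
These correspond bijectively to the discrete series representations of a finite
list of classical reductive groups. The first group on the list is the group
itself, and it accounts for the $q$-analogue of Harish-Chandra's discrete series.
The others account for higher rank analogues of the strange series of
$SU_q(1,1)$. We compute all formal degrees and prove Blattner's multiplicity
formula.
\end{abstract}

\maketitle

\section{Introduction}

Harmonic analysis on non-compact quantum real groups began with $SU_q(1,1)$. On
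functions of a fixed type the Casimir element acts as a second order
$q$-difference operator. Its spectral analysis produces the little $q$-Jacobi
function transform \cite{K}, and the big $q$-Jacobi and Askey-Wilson function
transforms of Koelink and Stokman \cite{KS1}, \cite{KS2}. Two phenomena without
classical counterpart appear in \cite{KS1}. The spectral problem becomes
tractable only after two $q$-intervals have been glued together, and the
Plancherel measure has extra mass points, which are attributed in \cite{KS2} to
the strange series. Koelink and Kustermans \cite{KK} built such a gluing into the
definition of the quantum group. Its regular representation was decomposed by
Groenevelt, Koelink and Kustermans \cite{GKK}.

Much less is available in higher rank. Voigt and Yuncken \cite{VY2} proved the
Plancherel formula for complex quantum groups, which have no discrete series. The
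holomorphic discrete series is treated in Vaksman's book \cite{Va}, and Bershtein
and Kolisnyk \cite{BK} found the spherical Plancherel measure of the quantum
matrix ball. We know of no analogue beyond rank one of Harish-Chandra's
classification \cite{HC} of the square integrable representations. The purpose of
this paper is to prove one, for all real forms with a compact Cartan subgroup.

We follow De Commer's approach to quantum real groups \cite{DC1}, \cite{DC2}, see
also \cite{DD}, \cite{DC4}. Its input is a quantum homogeneous space for the
compact form, and the representations of the real form are the equivariant
bimodules over this space. In rank one the input is the equatorial Podle\'s
sphere, from which the quantum group of \cite{KK} is recovered in \cite{DC1}. In
general we use the quantized orbits proposed in \cite{DC2}, and we give a
self-contained definition of the regular representation in section \ref{sreg}. We
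do not compare these orbits with the coideals used in \cite{DC4}.

Let $G_\CC$ be a simply connected complex semisimple group with compact torus
$T$. A real form containing $T$ can be written as
$G_\ep=\{g \mid g^*\ep g=\ep\}$, where $\ep\in T$ has central square. Let $I$ be
the orbit of $\ep$ under the Weyl group $W$. The gluing now takes place over the
finite set $I$. Our main result, Theorem \ref{main}, gives a bijection
\[
\{\text{discrete series of the quantum group}\}\longleftrightarrow
\bigsqcup_{(\ep,\eta)\in W\backslash (I\times I)}
\{\text{discrete series of } G_\ep\cap G_\eta\}
\]
which preserves the multiplicities of types. The representation with
Harish-Chandra parameter $\zeta$ has formal degree
\[
\prod_{\alpha>0}\bigl|q^{-(\zeta,\alpha)}-\delta^\alpha q^{(\zeta,\alpha)}\bigr|,
\qquad \delta=\ep\eta^{-1}.
\]
The pairs with $\ep=\eta$ give the $q$-analogue of the classical discrete series,
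and the other pairs give the strange series. In Theorem \ref{measure} we also
determine the whole spectral measure of the Casimir operators, continuous part
included. We do not classify the individual representations in the continuous
spectrum.

The proofs rest on a trace formula. It expresses the Plancherel functional
through tensor products of two highest weight modules, and the discrete series
turn out to be the spaces of singular vectors of dominant weight in these tensor
products. Several ingredients are adapted from earlier work. The highest weight
modules were shown to be unitary in \cite{DC2} for Hermitian real forms, see also
\cite{DM} for type $A$, and invariant measures on the associated orbits are
studied in \cite{DC3}. Jacobi matrices like those of section \ref{shw} occur in
\cite{KV} and \cite{DC1}. Our use of residual cosets and of positivity is
modelled on Heckman and Opdam \cite{HO}, \cite{O}, and the irreducibility
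argument on Bernstein and Gelfand \cite{BG}.

The paper is arranged in the following way.

In section \ref{shw} we construct the highest weight modules and their invariant
functional. In section \ref{sreg} we use them to define the regular
representation.

In section \ref{strace} we prove the trace formula and study the singular
vectors.

In section \ref{smeasure} we compute the spectral measure of the Casimir
operators, and in section \ref{spoint} we determine its mass points.

In section \ref{smain} we classify the discrete series. Section \ref{sex}
contains examples.

{\it Notations:} The number $0<q<1$ is fixed, $\ZZ_+=\{0,1,\ldots\}$ and
$\NN=\{1,2,\ldots\}$. The root system $\Sigma$ of $G_\CC$ lies in a Euclidean
space $\mathfrak a$. It has simple roots $\alpha_1,\ldots,\alpha_r$, fundamental
weights $\varpi_i$, weight lattice $P$, dominant weights $P_+$ and positive root
cone $Q_+$, and $\rho=\sum\varpi_i$. For $t\in T_\CC=\Hom(P,\CC^*)$ we write
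$t^\lambda$ for its value at $\lambda$, and $t_i=t^{\varpi_i}$. We define
$q^\nu\in T_\CC$ and $\log|t|\in\mathfrak a$ by
$(q^\nu)^\lambda=q^{(\nu,\lambda)}$ and $(\log|t|,\lambda)=\log|t^\lambda|$. By
Steinberg's theorem the stabilizer of $t$ in $W$ is generated by the reflections
$s_\alpha$ with $t^\alpha=1$. If there are none, $t$ is called regular. We put
\[
D=\prod_{\alpha>0}\bigl(e^{\alpha/2}-e^{-\alpha/2}\bigr),\qquad
\chi_\lambda=D^{-1}\sum_{w\in W}\det(w)e^{w(\lambda+\rho)},\qquad
\cZ=\CC[T_\CC]^W.
\]
Formal series are expanded in powers of the $e^{-\alpha_i}$, and $[e^\zeta]$
denotes the coefficient of $e^\zeta$.

\section{The highest weight modules}\label{shw}

In this section we attach a unitary highest weight module to each point of $I$,
and we show that the sum of their quantum traces is invariant.

Let $U=U_q(\mathfrak g)$ have generators $E_i$, $F_i$, $K_\omega$
($\omega\in P$), antipode $S$, and comultiplication
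\[
\Delta(E_i)=E_i\otimes 1+K_i\otimes E_i,\qquad
\Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i,\qquad K_i=K_{\alpha_i}.
\]
The compact involution is $K_\omega^*=K_\omega$, $E_i^*=G_i:=F_iK_i$. With
$q_i=q^{(\alpha_i,\alpha_i)/2}$ we have
$K_\omega E_i=q^{(\omega,\alpha_i)}E_iK_\omega$ and
\begin{equation}\label{comm}
E_iG_j-q^{-(\alpha_i,\alpha_j)}G_jE_i=\delta_{ij}\frac{1-K_i^2}{q_i^{-1}-q_i}.
\end{equation}
The letters $V,V'$ denote finite dimensional unitary modules of type one, and
$V_\lambda$ is the simple one of highest weight $\lambda$. Their matrix
coefficients span the function algebra $\cO$ of the compact quantum group.

A {\it signature} is an element $\ep\in T$ with $\ep^\alpha=\pm1$ for all roots. A
$U$-module has signature $\ep$ if it is a direct sum of finite dimensional weight
spaces, with weights $\mu\in\mathfrak a$ in finitely many sets $\mu_0-Q_+$, on
which $K_\omega$ acts as $\kappa^\omega q^{(\omega,\mu)}$. Here $\kappa\in T$ is
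fixed with $\kappa^{-2}=\ep$. We write $k_\omega$ for the operator which is
$q^{(\omega,\mu)}$ on weight $\mu$. The action of the subalgebra $U^{ev}$
generated by the $E_i$, $G_i$ and $K_{2\omega}$ extends to $U$ for each choice of
$\kappa$, and we are free to make this choice.

We use the following known results. For (a)--(c) see \cite{J} and \cite{VY1}.

{\bf (a)} Let $B\subset U$ be the subalgebra of locally finite elements for
$\ad(X)b=X_{(1)}bS(X_{(2)})$, and $\beta:B\to B\otimes\cO$ the corresponding
coaction. Then $\Delta(B)\subset U\otimes B$. The algebra $B$ is spanned by the
entries of the Hermitian matrices $Z_\lambda\in\End(V_\lambda)\otimes U$ obtained
from $\mathcal R_{21}\mathcal R$, where
$\mathcal R=(1+\sum(q_i^{-1}-q_i)E_i\otimes F_i+\cdots)q^{-(\cdot,\cdot)}$ is the
universal $R$-matrix. We have $\beta(Z_\lambda)=u_\lambda^*Z_\lambda u_\lambda$,
with $u_\lambda$ the unitary corepresentation on $V_\lambda$. The diagonal entry
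of $Z_\lambda$ at the highest weight is $K_{-2\lambda}$, and the localization of
$B$ at these elements is $U^{ev}$.

{\bf (b)} The centre of $U$ consists of the $\ad$-invariant elements and has the
basis $C_\lambda=\Tr_{V_\lambda}(K_{2\rho}Z_\lambda)$. We identify it with $\cZ$
by $C_\lambda\mapsto\chi_\lambda$. On a module of signature $\ep$ and highest
weight $\zeta-\rho$ it acts by evaluation at $\ep q^{-2\zeta}$. A module of
signature $\ep$ is the direct sum of the generalized eigenspaces of the centre,
called blocks. The character of the block at $Wz$ is a linear combination of the
$e^\zeta/D$ with $\ep q^{-2\zeta}\in Wz$.

{\bf (c)} Let $M$ be a Verma module of any signature, with highest weight
$\zeta-\rho$ and $\zeta$ dominant. Then $B$ maps onto the locally finite part of
$\End(M)$. Equivalently, every $U$-linear map $M\to V\otimes M$ is given by an
invariant element of $V\otimes B$.

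{\bf (d)} Let $\sigma_i$ be the representation of $\cO$ on
$\ell^2=\ell^2(\ZZ_+)$ obtained by restriction to the $i$th copy of
$SU_{q_i}(2)$, whose fundamental matrix acts as
\begin{equation}\label{su2}
u=\begin{pmatrix}a&-q_ic\\ c&a^*\end{pmatrix},\qquad
af_l=\sqrt{1-q_i^{2l}}\,f_{l-1},\qquad cf_l=q_i^lf_l.
\end{equation}
Let $\sigma_T$ be the restriction to $T$, acting on $L^2(T)$. If
$s_{i_1}\cdots s_{i_n}$ is a reduced expression of the longest element $w_0$,
then the Haar state is normal in
$\sigma_{i_1}\otimes\cdots\otimes\sigma_{i_n}\otimes\sigma_T$, see \cite{RY}.

If $\phi$ is an $\ad$-invariant functional on $B$, then $\phi(Z_\lambda)$ is a
scalar matrix by (a). Hence
\begin{equation}\label{Schur}
D(q^{-2\rho})\,\phi(C_\lambda)=D\bigl(q^{-2(\lambda+\rho)}\bigr)\,
\phi(K_{-2\lambda}).
\end{equation}

We now fix a $W$-orbit $I$ of signatures. For any signature $\ep$ let
$\Sigma_\ep=\{\alpha\in\Sigma \mid \ep^\alpha=1\}$, and let $\rho_\ep$ and
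$D_\ep$ be the analogues of $\rho$ and $D$ for $\Sigma_\ep$. If
$\ep^{\alpha_i}=1$, then $s_i\ep=\ep$ and $(\rho_\ep,\alpha_i^\vee)=1$. Otherwise
$s_i\ep\neq\ep$ and $\rho_{s_i\ep}=s_i\rho_\ep$. Thus
\begin{equation}\label{sym}
s_iD_\ep=-\ep^{\alpha_i}D_{s_i\ep},
\end{equation}
and the regular points $\ep q^{-2\rho_\ep}$ ($\ep\in I$) lie in one orbit $Wx$.
Moreover
\begin{equation}\label{Weyl}
\sum_{\ep\in I}\ep^\lambda D_\ep\bigl(q^{-2(\lambda+\rho)}\bigr)
=|D(x)|\,\chi_\lambda(x).
\end{equation}
Indeed, the left side is a combination of the $y^{\lambda+\rho}$ ($y\in Wx$) with
unimodular coefficients, these alternate by \eqref{sym}, and the sum is positive
at $\lambda=0$.

Let $L_\ep$ be the simple module of signature $\ep$ and highest weight
$\rho_\ep-\rho$. Let $\theta_\ep$ be the automorphism of $U$ which fixes $E_i$
and $G_i$ and sends $K_\omega$ to $\ep^{-\omega}K_\omega$. Then $L_\ep$ has a
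non-degenerate Hermitian form, positive on the highest weight vector, for which
$X\in U$ has adjoint $X^\star=\theta_\ep(X)^*$. On $B$ this involution reads
$Z_\lambda^\star=\ep^{-2\lambda}Z_\lambda$. So it does not depend on $\ep\in I$,
and $\beta$ preserves it. We let $B$ act on $L_\ep\otimes\ell^2$ through
$(\id\otimes\sigma_i)\beta$, and we write $s_i\cdot\mu=s_i(\mu+\rho)-\rho$.

\begin{lem}\label{rankone}
Let $\ep\in I$ and $1\leq i\leq r$.

{\bf (i)} If $\ep^{\alpha_i}=-1$, then the kernels of $E_i$ in $L_\ep$ and in
$L_{s_i\ep}$ are isometric, by a map which takes weight $\mu$ to weight
$s_i\cdot\mu$.

{\bf (ii)} If the form on $L_\ep$ is positive definite, then the completion of
$L_\ep\otimes\ell^2$ contains a dense orthogonal direct sum of copies of the
$B$-modules $L_\ep$ and $L_{s_i\ep}$.
\end{lem}

\begin{proof}
We drop the index from $E_i,G_i,\alpha_i,\varpi_i$ and write $p=q_i$.

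{\it Step 1.} For $w\in\ker E$ of weight $\mu$ put $m=(\mu,\alpha^\vee)$,
$y=\ep^\alpha p^{2m+2}$ and $A=\ep^\varpi q^{-2(\varpi,\mu)}$. By \eqref{comm},
\[
EG^kw=p^{1-4k}(p^{-1}-p)^{-2}(1-p^{2k})(p^{2k}-y)\,G^{k-1}w .
\]
If $\ep^\alpha=-1$, these coefficients are positive for all $k\geq1$. If
$\ep^\alpha=1$, then $G$ kills the highest weight vector and is therefore locally
nilpotent. In that case $m\in\ZZ_+$ and the coefficients are positive for
$k\leq m$. Hence $L_\ep$ is the orthogonal direct sum of the strings $\CC[G]w$,
where $w$ runs through an orthogonal weight basis of $\ker E$, and the form is
definite on each string. Since $\ker E\simeq L_\ep/GL_\ep$, the PBW theorem gives
\begin{equation}\label{PBW}
\ch(\ker E)\leq e^{\rho_\ep-\rho}\prod_{\gamma>0,\,\gamma\neq\alpha}
(1-e^{-\gamma})^{-1}.
\end{equation}

Let $z$ be the $2\times2$ block of $Z_\varpi$ at the weights $\varpi$ and
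$\varpi-\alpha$. Its entries are $z_{11}=K_{-2\varpi}$,
$z_{12}=z_{21}^*=p^{-1/2}(p^{-1}-p)z_{11}G$ and
$z_{22}=z_{21}z_{11}^{-1}z_{12}+z_{11}K_{2\alpha}$. On the normalized basis $e_k$
of a string we find
\[
z_{11}e_k=Ap^{2k}e_k,\quad
z_{12}e_k=A\sqrt{(1-p^{2k+2})(p^{2k+2}-y)}\,e_{k+1},\quad
z_{22}=A(1+y)-p^2z_{11},
\]
and $z/A$ is Hermitian. This is a representation of a Podle\'s sphere \cite{P},
whose relations are preserved by the coaction. So $\tilde z=u^*zu/A$, with $u$ as
in \eqref{su2}, satisfies $\tilde z_{11}\tilde z_{12}=p^2\tilde z_{12}\tilde z_{11}$ and
\begin{equation}\label{Podles}
\tilde z_{12}\tilde z_{21}=(1-\tilde z_{11})(\tilde z_{11}-y),\qquad
\tilde z_{21}\tilde z_{12}=(1-p^2\tilde z_{11})(p^2\tilde z_{11}-y).
\end{equation}

{\it Step 2.} Call the closed span of the $e_k\otimes f_l$ with $l-k=n$ the $n$th
sector. The operator $\tilde z_{12}$ raises $n$ by one. On each sector
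$\tilde z_{11}$ is a Jacobi matrix, with diagonal and off-diagonal entries
\[
p^{2k}(1-p^{2l})+(1+y-p^{2k+2})p^{2l},\qquad
p^l\sqrt{(1-p^{2k+2})(p^{2k+2}-y)(1-p^{2l+2})}.
\]
It is of trace class and its eigenvalues are simple. If we apply $\tilde z_{21}$
repeatedly to an eigenvector with non-zero eigenvalue, we must reach zero. By
\eqref{Podles} the eigenvalue is therefore $p^{2j}$ or $yp^{2j}$ with
$j\in\ZZ_+$. Let $d_n,d_n'\in\{0,1\}$ be the multiplicities of $1$ and $y$ in the
$n$th sector.

Suppose that $y<0$. A null vector satisfies
$v_{k+1}=-(p^{-1}+o(1))v_{k-1}+o(1)v_k$, so it is zero if it is square summable.
Any other eigenvector satisfies $|v_k|\leq Cp^k\sup_{j\geq k-1}|v_j|$, so it
decays faster than every exponential. By \eqref{Podles}, the multiplicities of
$p^{2j}$ and $yp^{2j}$ in the $n$th sector are $d_{n-j}$ and $d'_{n-j}$. Summing
the diagonal entries gives
\[
\sum_{j\geq0}(d_{n-j}+yd'_{n-j})p^{2j}=\frac{1+yp^{2\max(n,0)}}{1-p^2}.
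\]
So $d_n+yd_n'$ equals $1+y$ for $n\leq0$ and $1$ for $n>0$. It follows that
$d_n=1$ for all $n$, and that $d_n'=1$ precisely for $n\leq0$. For $y=-1$ one
uses here that $d_n=1$ by norm continuity in $y$.

Suppose that $y>0$. Then the sectors are finite dimensional, and \eqref{Podles}
confines the spectrum to $[p^{2m},1]$. The $n$th sector has dimension
$d_n+\cdots+d_{n-m}$, and counting shows that $d_n=1$ precisely for $n\geq-m$.

{\it Step 3.} Let $\mathcal E$ be the algebraic direct sum, over all strings and
sectors, of the spaces of sequences decaying faster than every exponential. We
claim that $U^{ev}\otimes\cO$ acts on $\mathcal E$, compatibly with the Hermitian
form. Only $E_j$ and $G_j$ with $j\neq i$ need comment. Write $E_jw$ as a finite
combination of vectors $G^{k'}w'$. By \eqref{comm}, $E_j$ maps the $k$th basis
vector of the string of $w$ to a combination of the $(k+k')$th basis vectors of
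the strings of these $w'$, with coefficients of at most exponential growth in
$k$. The same holds for the adjoint $G_j$, because by \eqref{PBW} only finitely
many $w$ have their weight in a given coset of $\ZZ\alpha$.

So $B$ acts on $\mathcal E$. Here $K_{-2\varpi}$ acts as $A\tilde z_{11}$, and
$K_{-2\varpi_j}$ acts as $K_{-2\varpi_j}\otimes1$ for $j\neq i$. The span $\cM$
of the eigenvectors of Step 2 is thus stable under $B$, and by (a) it is a
$U^{ev}$-module. The eigenvalue $p^{2j}$ corresponds to signature $\ep$ and
weight $\mu-j\alpha$. The eigenvalue $yp^{2j}$ corresponds to signature $s_i\ep$
and weight $s_i\cdot\mu-j\alpha$.

Let $b\in B$ have weight $\gamma$. Then $(\id\otimes\sigma_i)\beta(b)$ is a sum
of terms $b'\otimes v$, where $b'$ has a weight $\gamma'\in\gamma+\ZZ\alpha$ and
$vc=q^{(\gamma+\gamma',\alpha)/2}cv$. Since $2\varpi-\alpha$ is orthogonal to
$\alpha$, the operator $Y=k_{\alpha-\varpi}\otimes c$ satisfies
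$bY=q^{(\varpi,\gamma)}Yb$. Hence $Y|A\tilde z_{11}|^{-1/2}$ commutes with $B$ on
$\cM$. In the $n$th sector it takes the values $p^{m+n-j}$ and $p^{n-j-1}$ on the
two kinds of eigenvectors. Let $\cM_{\eta,s}$ be the submodule of signature
$\eta$ on which it equals $s$. By Step 2 the following pairs occur:
\[
\begin{cases}
\eta=\ep,\ s\in p^{\ZZ_+}&\text{if }\ep^\alpha=1,\\
\eta=\ep,\ s\in p^{(\rho_\ep,\alpha^\vee)+\ZZ}\quad\text{and}\quad
\eta=s_i\ep,\ s\in p^{-\NN}&\text{if }\ep^\alpha=-1.
\end{cases}
\]
Each string of $L_\ep$ contributes exactly one string to each $\cM_{\eta,s}$, of
the same length and sign. Its top weight is $\mu$ if $\eta=\ep$, and
$s_i\cdot\mu$ otherwise.

{\it Step 4.} If $\eta=\ep$, then $\cM_{\eta,s}$ has the character of $L_\ep$ and
is therefore isomorphic to it. Let $\eta\neq\ep$. By \eqref{PBW} the highest
weight of $\cM_{\eta,s}$ is $\rho_\eta-\rho$, so $L_\eta$ is a subquotient. In
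any module $N$ of signature $\eta$ the kernel of $E$ has character
$(1-e^{-\alpha})\ch N$. Hence
$\ch(\ker E|_{L_\eta})\leq s_i\cdot\ch(\ker E|_{L_\ep})$. Interchanging $\ep$ and
$\eta$ shows that equality holds, so $\cM_{\eta,s}\simeq L_\eta$. In both cases
the form on $\cM_{\eta,s}$ is invariant and positive on the highest weight
vector, so it is a positive multiple of the form on $L_\eta$. Both assertions
follow.
\end{proof}

\begin{prop}\label{unitary}
The form on $L_\ep$ is positive definite, and $\ch L_\ep=D_\ep/D$.
\end{prop}

\begin{proof}
Let $n_\ep=\sum n_\ep(\mu)e^\mu$, where $n_\ep(\mu)$ is either the dimension of
the weight space throughout, or throughout the number of positive squares minus
the number of negative squares of the form on it. We show that
$R_\ep=Dn_\ep-D_\ep$ vanishes in both cases.

We have $s_iR_\ep=-\ep^{\alpha_i}R_{s_i\ep}$. This follows from \eqref{sym}
together with Lemma \ref{rankone}{\bf (i)} if $\ep^{\alpha_i}=-1$, and with the
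decomposition into finite definite strings if $\ep^{\alpha_i}=1$. So $w$ maps the
support of $R_\ep$ onto that of $R_{w\ep}$. Conjugating a root of $\Sigma_\ep$ to
a simple root, we also see that no point of the support of $R_\ep$ is orthogonal
to a root of $\Sigma_\ep$.

If the $R_\ep$ are non-zero, some $R_\ep$ therefore has a dominant point
$\nu=\rho_\ep+\xi$ in its support. Here $0\neq-\xi\in Q_+$, so $(\nu,\xi)\leq0$.
For every simple root $\gamma$ of $\Sigma_\ep$ the number
$(\nu,\gamma^\vee)=1+(\xi,\gamma^\vee)$ is a positive integer. Hence
$(\rho_\ep,\xi)\geq0$ and $(\nu,\xi)\geq(\xi,\xi)>0$, a contradiction.
\end{proof}

Let $\cH_\ep$ be the completion of $L_\ep$. The central element
$\Tr_{V_\lambda}(K_{2\rho}Z_\lambda^2)$ acts on $L_\ep$ as a scalar. Up to a
phase it is a sum of positive multiples of $b^\star b$, with $b$ running over the
entries of $Z_\lambda$. So $B$ acts on $\cH_\ep$ by bounded operators. The
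spectral projections of the $K_{-2\varpi_i}$ separate weights and signatures.
Hence the weak closure of $B$ on $\bigoplus_\ep\cH_\ep$ consists of all block
diagonal operators.

\begin{prop}\label{inv}
The functional $\omega_I(b)=\sum_{\ep\in I}\Tr_{\cH_\ep}(k_{-2\rho}b)$ on $B$ is
$\ad$-invariant.
\end{prop}

\begin{proof}
Applying the Haar state to the second leg of $\beta(b)$ gives a central element.
Let $\phi(b)$ be its value at $x$, which is the scalar by which it acts on every
$\cH_\ep$. The functional $\phi$ is invariant. Tensoring $\cH_\ep$ with
$\sigma_i$ gives a direct sum of copies of the $\cH_\eta$, by Lemma
\ref{rankone}{\bf (ii)}. So does tensoring with $\sigma_T$, since the weight
grading implements the action of $T$. By (d) we conclude that
$\phi(b)=\Tr(\varrho b)$ for a block diagonal positive trace class operator
$\varrho$. As $\phi$ vanishes on non-zero weights, $\varrho$ preserves the weight
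spaces.

Put $g=K_{-2\varpi_i}$, so that $E_ig$ and $gE_i$ lie in $B$. Then
$\phi(E_igbg)=q_i^{-2}\phi(gbgE_i)$ for all $b\in B$. For $b$ of weight
$-\alpha_i$ this is invariance under $E_i$, and for other weights both sides
vanish. By weak density, $\varrho E_i=q_i^{-2}E_i\varrho$ on $L_\ep$. So the
Hermitian operator $\varrho k_{2\rho}$ commutes with all $E_i$ and $G_i$, and is
a scalar $c_\ep$ on $L_\ep$. Now \eqref{Schur} and Proposition \ref{unitary} give
\[
D(q^{-2\rho})\chi_\lambda(x)=\sum_{\ep\in I}c_\ep\,\ep^\lambda
D_\ep\bigl(q^{-2(\lambda+\rho)}\bigr),\qquad\lambda\in P_+ .
\]
By \eqref{Weyl} and the linear independence of characters, all $c_\ep$ are equal
to $D(q^{-2\rho})/|D(x)|$.
\end{proof}

\section{The regular representation}\label{sreg}

In this section we define the Hilbert spaces of functions of a given type, their
Hecke algebras, and the Plancherel functional.

The unitary antipode $j(X)=K_\rho S(X)K_{-\rho}$ is an involutive
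anti-automorphism which commutes with $*$ and sends $C_\lambda$ to
$C_{-w_0\lambda}$. Let $U$ act on the conjugate space $\overline{L}_\eta$ by
$X\overline v=\overline{j(X)^\star v}$. This is a lowest weight module on which
$j(B)$ acts boundedly. The adjoint of $X$ on it is $\theta_\eta'(X)^*$, where
$\theta'_\eta=j\theta_\eta j$. The centre acts on it by evaluation at $x^{-1}$.
It acts in the same way on $L_{\eta^{-1}}$, because $-\rho_\eta$ is conjugate to
$\rho_\eta$ under the Weyl group of $\Sigma_\eta$.

Write $\Delta^2=(\Delta\otimes\id)\Delta$. We define
\begin{align*}
\cH(V)&=\bigoplus_{\eta,\ep\in I}\overline{\cH}_\eta\otimes V\otimes\cH_\ep,\\
\cA(V,V')&=\{h\in U\otimes\Hom(V,V')\otimes B \mid
h\Delta^2(X)=\Delta^2(X)h\ \text{ for all }X\in U\},
\end{align*}
and $\cA(V)=\cA(V,V)$. The elements $\Delta^2(C_\lambda)$ are central in
$\cA(V)$. We denote them again by $C_\lambda$ and call them the Casimir
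operators.

\begin{lem}\label{star}
The elements of $\cA(V,V')$ are bounded operators $\cH(V)\to\cH(V')$, with
adjoints in $\cA(V',V)$. The Casimir operators are self-adjoint.
\end{lem}

\begin{proof}
The condition on $h$ says that the action $a\mapsto S(X_{(1)})aX_{(2)}$ on its
first leg agrees with the adjoint action on the other two legs. The latter is
locally finite, so the first legs of $h$ lie in $S(B)=j(B)$. Thus $h$ is bounded.
Its adjoint is $((\theta'_\eta\otimes\id\otimes\theta_\ep)h)^*$, which does not
depend on $\eta,\ep\in I$. One checks on generators that
\begin{equation}\label{theta}
(\theta'_\eta\otimes\id\otimes\theta_\ep)\Delta^2=\Delta^2\theta_\eta'\theta_\ep,
\end{equation}
so the adjoint again commutes with $\Delta^2(U)$. Finally
$\theta_\ep(C_\lambda)=\ep^{2\lambda}C_\lambda$,
$\theta'_\eta(C_\lambda)=\eta^{-2\lambda}C_\lambda$ and $\ep^2=\eta^2$.
\end{proof}

Let $\cN(V)$ be the weak closure of $\cA(V)$ on $\cH(V)$. The {\it Plancherel
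functional} is the faithful normal positive functional
\[
\tau(h)=D(q^{-2\rho})\Tr\bigl((k_{2\rho}\otimes k_{-2\rho}\otimes k_{-2\rho})h\bigr),
\qquad h\in\cN(V).
\]
On the first and third legs it is given by the invariant functionals
$\omega_I\circ j$ and $\omega_I$.

\begin{Def}
A unitary representation $\pi$ of the quantum real group attached to $I$ consists
of Hilbert spaces $\pi(V)$ and linear maps $h\mapsto\pi(h)$ from $\cA(V,V')$ to
the bounded operators $\pi(V)\to\pi(V')$. These maps must factor through the
action on the spaces $\cH(V)$ and preserve units, products and adjoints.

An irreducible $\pi$ belongs to the discrete series if it extends to a normal
representation of each $\cN(V)$. Let $1_\pi$ be its central support. We say that
$\pi$ has formal degree $d_\pi$ if $\tau(h1_\pi)=d_\pi\Tr\pi(h)$ for all $V$ and
all $h\in\cA(V)$.
\end{Def}

\begin{rem}
The following interpretations are not used in the proofs. By \eqref{theta},
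$\overline L_\ep\otimes V\otimes L_\ep$ is a unitary module for the real form
$K_\omega^\star=K_\omega$, $E_i^\star=\ep^{\alpha_i}F_iK_i$ of $U$, which
corresponds to $G_\ep$. By Proposition \ref{unitary}, $L_\ep$ is a Fock space on
the positive non-compact roots. So this module is the $q$-analogue of
$L^2(G_\ep\times_KV)$, with $K$ the maximal compact subgroup, and $\pi(V)$ is the
analogue of $\Hom_K(V,\pi)$. Furthermore, let $\mathcal B$ be the image of $B$ on
$\bigoplus_\ep\cH_\ep$. Applying $S$ to the first leg identifies the image of
$\cA(V,V')$ with the space of equivariant bimodule maps
$\mathcal B\otimes V\otimes\mathcal B\to\mathcal B\otimes V'\otimes\mathcal B$.
This is the description mentioned in the introduction.
\end{rem}

\section{The trace formula}\label{strace}

The algebra $\cA(V)$ acts on every tensor product with middle factor $V$. In this
section we replace the lowest weight factor of $\cH(V)$ by a highest weight
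module, and consider
\[
N_{\eta\ep}(V)=L_{\eta^{-1}}\otimes V\otimes L_\ep,\qquad \eta,\ep\in I.
\]
This module has signature $\delta=\ep\eta^{-1}$, and $\delta^2=1$. Its weight
spaces are finite dimensional $\cA(V)$-modules. For $h\in\cA(V)$ and a real point
$u=\delta q^{-2\zeta}$ of $T_\CC$ we put
\begin{equation}\label{cu}
c_u(h)=\delta^\rho\sum_{\ep\eta^{-1}=\delta}[e^\zeta]\Bigl(D\sum_\mu
\Tr\bigl(h\,|\,N_{\eta\ep}(V)_\mu\bigr)e^\mu\Bigr),
\end{equation}
and $c_u(h)=0$ at all other points. The points with $c_u(h)\neq0$ lie in finitely
many sets $u_0q^{2Q_+}$. For $h=1$ we obtain the integers
\begin{equation}\label{cu1}
c_u=\delta^\rho\sum_{\ep\eta^{-1}=\delta}[e^\zeta]
\Bigl(\frac{D_\ep D_\eta}{D}\ch V\Bigr).
\end{equation}

\begin{prop}\label{trace}
For each $h\in\cA(V)$ there is a $\lambda_0\in P_+$ such that
\begin{equation}\label{tf}
\tau(hC_\lambda)=\sum_uc_u(h)\,u^{\lambda+\rho},\qquad\lambda\in\lambda_0+P_+,
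\end{equation}
with absolute convergence. For $h=1$ we may take $\lambda_0=0$, and
\begin{equation}\label{moments}
\tau(C_\lambda)=|D(x)\chi_\lambda(x)|^2\,\frac{\ch V}{D}
\bigl(q^{-2(\lambda+\rho)}\bigr).
\end{equation}
\end{prop}

\begin{proof}
Consider the partial trace
\[
\mathbb E=\id\otimes\Tr_V(k_{-2\rho}\,\cdot)\otimes\omega_I:\
U\otimes\End(V)\otimes B\to U .
\]
By Proposition \ref{inv} it intertwines the adjoint action through $\Delta^2$
with $\ad$. Hence $b\mapsto\mathbb E(h\Delta^2(b))$ is an $\ad$-equivariant map
from $B$ to $U$, and so it takes its values in $B$. Applying Proposition
\ref{inv} to the orbit $I^{-1}$, we obtain an invariant functional
\[
\phi(b)=\omega_{I^{-1}}\bigl(\mathbb E(h\Delta^2(b))\bigr),\qquad b\in B.
\]
The element $\mathbb E(hC_\lambda)$ is central. It acts by the same scalar on
$\overline L_\eta$ and on $L_{\eta^{-1}}$, and $\omega_{I^{-1}}(1)=\omega_I(1)$.
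Together with \eqref{Schur} this gives
\[
\tau(hC_\lambda)=D(q^{-2\rho})\phi(C_\lambda)
=D\bigl(q^{-2(\lambda+\rho)}\bigr)\phi(K_{-2\lambda}).
\]
For $a\in U$ the operator $aK_{-2\lambda}$ is bounded on $\cH_{\eta^{-1}}$ once
$\lambda$ is sufficiently dominant, by (a). Choose $\lambda_0$ such that this
holds for the finitely many first legs of $h$. Since $K_{-2\lambda}$ is
group-like, $\phi(K_{-2\lambda})$ is then the trace of a trace class operator on
the completion of $\bigoplus N_{\eta\ep}(V)$, namely
\[
\phi(K_{-2\lambda})=\sum_{\eta,\ep}(\ep\eta^{-1})^\lambda\sum_\mu
\Tr\bigl(h\,|\,N_{\eta\ep}(V)_\mu\bigr)q^{-2(\lambda+\rho,\mu)}.
\]
This proves \eqref{tf}. Formula \eqref{moments} follows from Proposition
\ref{unitary} and \eqref{Weyl}.
\end{proof}

For dominant $\zeta\in\mathfrak a$ we introduce the space of singular vectors
\begin{equation}\label{sing}
\pi_{\eta\ep\zeta}(V)=\{v\in N_{\eta\ep}(V)_{\zeta-\rho} \mid
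E_iv=0\text{ for all }i\}.
\end{equation}
The elements of $\cA(V,V')$ map $\pi_{\eta\ep\zeta}(V)$ to
$\pi_{\eta\ep\zeta}(V')$.

\begin{prop}\label{singprop}
Let $z=\delta q^{-2\zeta}$ with $\delta^2=1$ and $\zeta$ dominant.

{\bf (i)} We have
$c_z(h)=\delta^\rho\sum_{\ep\eta^{-1}=\delta}\Tr(h\,|\,\pi_{\eta\ep\zeta}(V))$
and $\dim\pi_{\eta\ep\zeta}(V)=[e^\zeta](D_\ep D_\eta D^{-1}\ch V)$.

{\bf (ii)} The map
$\cA(V)\to\bigoplus_{\ep\eta^{-1}=\delta}\End(\pi_{\eta\ep\zeta}(V))$ is
surjective.
\end{prop}

\begin{proof}
{\bf (i)} Let $N$ be any module of signature $\delta$. As $\zeta$ is dominant,
(b) shows that the block of $N$ at $Wz$ has no weights above $\zeta-\rho$. Its
weight space of weight $\zeta-\rho$ is therefore the space of all singular
vectors of this weight in $N$, and it has dimension $[e^\zeta](D\ch N)$. Apply
this to $N_{\eta\ep}(V)$ and to the generalized eigenspaces of $h$ in it.

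{\bf (ii)} Let $N$ be the direct sum of the $N_{\eta\ep}(V)$ with
$\ep\eta^{-1}=\delta$. We choose the square roots in the first factors so that
all summands have the same $\kappa$. Another choice would only conjugate the
action of $j(B)$ on $L_{\eta^{-1}}$ by signs depending on the weight. It changes
neither \eqref{cu} nor the isomorphism class of \eqref{sing}.

Let $\mathcal F$ be the locally finite part of $U\otimes\End(V)\otimes B$ for the
adjoint action through $\Delta^2$. It contains $B\otimes1\otimes1$,
$\Delta(B)\otimes1$, $\Delta^2(B)$ and $\End_U(V)$. Using the elements
$K_{-2\varpi_i}$ in these three copies of $B$, we see that an
$\mathcal F$-submodule of $N_{\eta\ep}(V)$ is graded by the weights of the three
factors. By (a) it is then stable under $E_i$ and $G_i$ acting on each factor
separately. So the $N_{\eta\ep}(V)$ are simple $\mathcal F$-modules. They are
inequivalent, because the first copy of $B$ detects $\eta$. By the density
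theorem, a given element of $\bigoplus\End(\pi_{\eta\ep\zeta}(V))$ is the
restriction of some $a\in\mathcal F$, which we may take of weight zero.

It remains to replace $a$ by an invariant element. Let $V'\subset\mathcal F$ be a
finite dimensional $\ad$-submodule containing $a$. Let $M$ be the Verma module of
signature $\delta$ with highest weight vector $m$ of weight $\zeta-\rho$. By the
proof of {\bf (i)}, the component of $a\otimes m\in V'\otimes M$ in the block at
$Wz$ is singular. By (c) it equals $\sum a_k\otimes b_km$ for an invariant
element $\sum a_k\otimes b_k$ of $V'\otimes B$. Then $h=\sum a_k\Delta^2(b_k)$
lies in $\cA(V)$.

For $v\in\pi_{\eta\ep\zeta}(V)$, the map $V'\otimes M\to N$ given by
$a'\otimes Xm\mapsto a'\Delta^2(X)v$ is $U$-linear. Hence $hv$ is the component
of $av$ in the block at $Wz$, which is $av$ itself.
\end{proof}

\section{The spectral measure of the Casimir operators}\label{smeasure}

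We fix $V$. By Lemma \ref{star} the Casimir operators have a joint resolution of
the identity $E$, with values in the centre of $\cN(V)$. Its support is a compact
set of points of $T_\CC/W$ at which all $\chi_\lambda$ are real. In this section
we recover the positive measure $\nu=\tau\circ E$ from its moments.

For $J\subset\{1,\ldots,r\}$ let $T_J=\{t\in T_\CC \mid t_j=1\text{ for }j\notin J\}$,
let $W_J$ be generated by the $s_i$ with $i\in J$, and let $P^J$ be the lattice
spanned by the $\varpi_j$ with $j\notin J$. A coset $\cL=uT_J$ is stable under
$W_J$, and $\log|\cL|$ is an affine space parallel to the $\alpha_i$ ($i\in J$).
We call its point $\Lambda$ nearest to the origin the {\it centre} of $\cL$, and
we put
\[
Y_\cL=\{t\in\cL \mid \log|t|=\Lambda\}.
\]
This is a translate of a compact torus of dimension $|J|$. We call $\cL$
{\it residual} if $(\Lambda,\alpha_j)>0$ for all $j\notin J$ and $c_u\neq0$ for
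some $u\in\cL$.

There are only finitely many residual cosets, since $|u_j|\geq1$ on $\cL$ for
$j\notin J$. The centre of a residual coset is dominant with stabilizer $W_J$.
So the $Y_\cL$ have disjoint images in $T_\CC/W$, and these images are the
quotients $Y_\cL/W_J$.

For a residual coset we define the meromorphic function
\begin{equation}\label{Psi}
\Psi_\cL(t)=\sum_{u\in\cL}c_u\prod_{i\in J}\frac{u_i}{t_i-u_i},\qquad t\in\cL,
\end{equation}
with $c_u$ given by \eqref{cu1}. We regard $\Psi_\cL$ as a distribution on
$Y_\cL$, with respect to the normalized Haar measure, by taking the boundary
value from larger $|t_i|$. Explicitly, with $\lambda_i=(\lambda,\alpha_i^\vee)$,
\begin{equation}\label{Fourier}
\langle\Psi_\cL,t^\lambda\rangle=\sum_{u\in\cL}c_uu^\lambda\prod_{i\in J}
\bigl(1_{\lambda_i>0}-1_{|u_i|>|t_i|}\bigr),\qquad\lambda\in P,
\end{equation}
where $|t_i|$ denotes the constant value on $Y_\cL$. The term indexed by $u$ is
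bounded by a constant times $|c_uu^\rho|e^{(\Lambda,\lambda)}$. Since \eqref{tf}
converges absolutely for $h=1$ and $\lambda=0$, the distribution $\Psi_\cL$ has
bounded Fourier coefficients.

\begin{lem}\label{residue}
For $f\in\cZ$ we have $\int f\,d\nu=\sum_\cL\langle\Psi_\cL,Df\rangle$, where the
sum is over the residual cosets.
\end{lem}

\begin{proof}
For $\xi\in\mathfrak a$ write $\xi=\xi_J+\sum_{i\in J}a_i^J\alpha_i$, with
$\xi_J$ orthogonal to the $\alpha_i$ ($i\in J$). Langlands' combinatorial lemma
\cite[Lemma 6.3]{A} states that
\[
\prod_{i=1}^r1_{\lambda_i>0}=\sum_J\prod_{i\in J}
\bigl(1_{\lambda_i>0}-1_{a_i^J>0}\bigr),
\]
where the sum is over the $J$ with $(\xi_J,\alpha_j)>0$ for all $j\notin J$. If
$Df=\sum g_\lambda e^\lambda$, then Proposition \ref{trace} gives
\[
\int f\,d\nu=\sum_\lambda g_\lambda\sum_uc_uu^\lambda\prod_{i=1}^r1_{\lambda_i>0}.
\]
Insert the lemma with $\xi=\log|u|$ and collect the terms by cosets $uT_J$. This
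produces \eqref{Fourier}.
\end{proof}

\begin{thm}[The spectral measure]\label{measure}
The measure $\nu$ is carried by the images of the finitely many compact tori
$Y_\cL$, with $\cL$ residual. Its restriction to $Y_\cL/W_J$ is the image of
\begin{equation}\label{nuL}
\nu_\cL=\frac{D(t)}{|W_J|}\sum_{w\in W_J}\det(w)\,\Psi_\cL(wt).
\end{equation}
In particular, the distribution $\nu_\cL$ is a positive measure on $Y_\cL$.
\end{thm}

\begin{proof}
Let $Y$ be the union of the $Y_\cL$, and suppose that $z\notin WY$ represents a
point of the support of $\nu$. Choose $g_0\in\cZ$ with $g_0(z)=1$ which vanishes
on all residual cosets not meeting $Wz$. The centres of the remaining residual
cosets are strictly shorter than $\log|z|$. If there are such cosets, take
$\varpi\in P$ with direction close to that of $\log|z|$, and put
$m_n=\sum_we^{nw\varpi}$. Then
$\limsup|m_n(z)|^{1/n}\geq|z^\varpi|$, which exceeds the exponential growth rate
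of $m_n$ on the remaining tori. So there is a function $g\in\cZ$, equal to $g_0$
or to some $g_0m_n$, with $|g(z)|>\sup_Y|g|$.

Let $f$ be the product of $g$ and the polynomial with conjugate coefficients.
Then $f=|g|^2$ on the support of $\nu$. Also $\sup_Y|f|<f(z)$, because $Y$ is
stable under complex conjugation. By positivity
$\liminf(\int f^nd\nu)^{1/n}\geq f(z)$. But the $\Psi_\cL$ have finite order, so
Lemma \ref{residue} gives $\limsup(\int f^nd\nu)^{1/n}\leq\sup_Y|f|$. This
contradiction proves the first assertion.

Let $e_\cL$ be the difference between the $W_J$-invariant lift of $\nu$ to
$Y_\cL$ and $\nu_\cL$. It has bounded Fourier coefficients, and
$\sum_\cL\langle e_\cL,f\rangle=0$ for all $f\in\cZ$. Suppose that some $e_\cL$
is non-zero, and choose such a coset with centre $\Lambda$ of maximal length. If
$\Lambda=0$, then $\cL=T_\CC$ is the only such coset, and we get $e_\cL=0$ at
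once.

Otherwise take $f=\sum_we^{w(\lambda+\varpi)}$, where $\lambda\in P$ is fixed and
$\varpi\in P^J$ tends to infinity in a narrow cone around $\Lambda$. All terms
are $o(e^{(\Lambda,\varpi)})$, except those with $w\in W_J$ on the cosets $\cL'$
with centre $\Lambda$. On such a coset $t^\varpi$ is a constant
$\kappa_{\cL'}^\varpi e^{(\Lambda,\varpi)}$, and the $\kappa_{\cL'}$ are distinct
unitary characters of $P^J$. We obtain
$\sum_{\cL'}\kappa_{\cL'}^\varpi\langle e_{\cL'},t^\lambda\rangle\to0$. Averaging
against $\kappa_\cL^{-\varpi}$ over large boxes in the cone gives
$\langle e_\cL,t^\lambda\rangle=0$ for every $\lambda$, a contradiction.
\end{proof}

The functions \eqref{Psi} may have poles on $Y_\cL$, so $\nu_\cL$ may give mass
to smaller tori. The next corollary shows that nothing more singular occurs. By a
subtorus we mean a translate of a closed connected subgroup.

\begin{cor}
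Each $\nu_\cL$ is a finite sum of absolutely continuous measures on subtori of
$Y_\cL$, points included.
\end{cor}

\begin{proof}
Replace the sum in \eqref{Fourier} by the sum over one coset of $T_{J'}$ which
meets $Y_\cL$, where $J'\subset J$, and the product by the product over $J'$.
Call the resulting distributions elementary, together with their
$W_J$-translates and the multiples of these by Laurent polynomials. An elementary
distribution is supported on a subtorus, and it is a smooth function there away
from finitely many smaller subtori.

Let $\gamma\in P$ and $t_0\in Y_\cL$. Multiply one of the sums just described by
$n^{-1}\sum_{k=1}^n(t/t_0)^{k\gamma}$ and let $n\to\infty$. A term survives
precisely if $u^\gamma=t_0^\gamma$ and, for all $i\in J'$ with $\gamma_i\neq0$,
we have $\gamma_i>0$ and $|u_i|=|t_i|$. The factors with these indices become
$1$. So this limit takes elementary distributions to finite sums of elementary
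distributions supported on $\{t^\gamma=t_0^\gamma\}$. Applied to a measure, the
same limit gives its restriction to that set.

Hence the restriction of $\nu_\cL$ to any subtorus is a finite sum of elementary
distributions supported there. It therefore has a smooth density away from
finitely many smaller subtori, and the result follows by induction on the
dimension.
\end{proof}

\section{The point spectrum}\label{spoint}

In this section we compute the Plancherel functional on the joint eigenspaces of
the Casimir operators. We write $1_z=E(\{Wz\})$.

\begin{lem}\label{singular}
If $z$ is not regular, then $1_z=0$.
\end{lem}

\begin{proof}
We may assume that $z\in Y_\cL$ with $\cL$ residual. Let $f_n$ be the average of
the characters $(t/z)^\lambda$ of $Y_\cL$ over a box of side $n$. Then
$\nu_\cL(\{z\})=\lim\langle\nu_\cL,f_n\rangle$. Since $D(z)=0$, the sum of the
absolute values of the Fourier coefficients of $Df_n$ is $O(1/n)$. By \eqref{nuL}
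and the boundedness of the Fourier coefficients of $\Psi_\cL$, the limit is zero.
As $\tau$ is faithful, $1_z=0$.
\end{proof}

\begin{prop}\label{atoms}
Let $z$ be regular, with $\Lambda=\log|z|$ dominant. Then
\[
\tau(h1_z)=D(z)\,c_z(h),\qquad h\in\cA(V).
\]
\end{prop}

\begin{proof}
The complex measure $\nu_h=\tau(hE(\cdot))$ is absolutely continuous with respect
to $\nu$. Let $W_J$ be the stabilizer of $\Lambda$, put $\cL=zT_J$, and let
$\tilde\nu_h$ be the $W_J$-invariant lift of $\nu_h$ to $Y_\cL$. Choose $f\in\cZ$
with $f(z)=1$ which is divisible by $D^2$ and vanishes on all residual cosets not
meeting $Wz$. A residual coset which meets $Wz$ is either $\cL$ or has a centre
shorter than $\Lambda$.

Let $\Gamma$ be a closed cone with non-empty interior whose non-zero vectors are
strictly dominant. If $\Lambda\neq0$, we take it so close to the direction of
$\Lambda$ that $(\Lambda,\cdot)>(\Lambda',\cdot)$ on $\Gamma\setminus\{0\}$
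whenever $\Lambda'\neq\Lambda$ is a conjugate of $\Lambda$ or of one of the
shorter centres. Fix a sufficiently dominant $\lambda_1$, and let
$\lambda\to\infty$ in $\lambda_1+\Gamma$. Theorem \ref{measure} and Weyl's
character formula give
\[
z^{-\lambda}\int f\chi_{\lambda-\rho}\,d\nu_h
=|W_J|\int_{Y_\cL}(t/z)^\lambda\,\frac{f}{D}(t)\,d\tilde\nu_h(t)+o(1).
\]
If $f=\sum f_\gamma e^\gamma$, then
$f\chi_{\lambda-\rho}=\sum f_\gamma\chi_{\lambda+\gamma-\rho}$. So by \eqref{tf}
the left hand side equals $\sum_uc_u(h)f(u)(u/z)^\lambda$.

For all but finitely many of the points $u$ in this sum we have
$(\log|u/z|,\cdot)<0$ on $\Gamma\setminus\{0\}$. By dominated convergence their
total contribution tends to zero. Choose a Laurent polynomial $g$ with $g(z)=1$
which vanishes at the finitely many other points $u\neq z$. Apply $g$ to both
sides as a difference operator in $\lambda$, enlarging $\lambda_1$ if necessary.
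We find
\[
|W_J|\int_{Y_\cL}(t/z)^\lambda\,\frac{fg}{D}(t)\,d\tilde\nu_h(t)
\longrightarrow c_z(h).
\]
Averaging over large boxes in $\lambda_1+\Gamma$ gives
$|W_J|\,\tilde\nu_h(\{z\})=D(z)c_z(h)$. Since $z$ is regular, the left hand side
is $\nu_h(\{Wz\})$.
\end{proof}

\section{The discrete series, its formal degrees and Blattner's formula}
\label{smain}

We now combine Propositions \ref{singprop} and \ref{atoms}. Let $\ep,\eta\in I$
and $\delta=\ep\eta^{-1}$. The group $G_\ep\cap G_\eta$ is the centralizer of
$\delta$ in $G_\ep$. It is reductive, with compact Cartan subgroup $T$, root
system $\Sigma_\delta$ and compact roots $\Sigma_\ep\cap\Sigma_\eta$. Let
$K_{\ep\eta}$ be the maximal compact subgroup of its identity component which
contains $T$.

We call $(\eta,\ep,\zeta)$ a {\it discrete parameter} if
\[
\zeta\in\rho_\delta+P,\qquad (\zeta,\alpha)\neq0\quad\text{for all }
\alpha\in\Sigma_\delta .
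\]
In that case let $\Pi_{\eta\ep\zeta}$ be the discrete series representation of
the identity component of $G_\ep\cap G_\eta$ with Harish-Chandra parameter
$\zeta$. The Weyl group of $T$ in $G_\ep\cap G_\eta$ is the stabilizer of
$(\ep,\eta)$ in $W$. So by \cite{HC} the $W$-orbits of discrete parameters label
the disjoint union of the discrete series of the groups $G_\ep\cap G_\eta$, with
$(\ep,\eta)$ running over $W\backslash(I\times I)$.

\begin{thm}[The discrete series]\label{main}
Let $(\eta,\ep,\zeta)$ be a discrete parameter with $\zeta$ dominant, and put
$\delta=\ep\eta^{-1}$ and $z=\delta q^{-2\zeta}$.

{\bf (i)} For suitable inner products, the spaces \eqref{sing} form an
irreducible unitary representation $\pi_{\eta\ep\zeta}$. It belongs to the
discrete series, the Casimir operator $C_\lambda$ acts on it by
$\chi_\lambda(z)$, and its formal degree is
\[
d(z)=\prod_{\alpha>0}\bigl(q^{-(\zeta,\alpha)}-\delta^\alpha q^{(\zeta,\alpha)}\bigr).
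\]

{\bf (ii)} If $V^{cl}$ is the representation of $G_\CC$ with the same character
as $V$, then
\[
\dim\pi_{\eta\ep\zeta}(V)=\dim\Hom_{K_{\ep\eta}}\bigl(V^{cl},\Pi_{\eta\ep\zeta}\bigr).
\]

{\bf (iii)} Every discrete series representation is of this form. For fixed $z$,
the $\pi_{\eta\ep\zeta}$ with $\ep\eta^{-1}=\delta$ are mutually inequivalent,
and they exhaust the discrete series representations on which the centre acts by
evaluation at $z$.

Consequently the discrete series is in bijection with the set of $W$-orbits of
discrete parameters.
\end{thm}

\begin{proof}
Let $D_c$ and $D_n$ be the products of $e^{\alpha/2}-e^{-\alpha/2}$ over the
positive compact and the positive non-compact roots of $G_\ep\cap G_\eta$. Then
$D_\ep D_\eta/D=D_c/D_n$. Blattner's formula, proved by Hecht and Schmid
\cite{HS}, states that an irreducible representation $\sigma$ of $K_{\ep\eta}$
occurs in $\Pi_{\eta\ep\zeta}$ with multiplicity
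$[e^\zeta](D_cD_n^{-1}\ch\sigma)$. So {\bf (ii)} follows from Proposition
\ref{singprop}{\bf (i)}. Every $\sigma$ occurs in some $V^{cl}$, hence
$\pi_{\eta\ep\zeta}(V)\neq0$ for some $V$.

We have $\delta^\rho D(z)=d(z)>0$. Propositions \ref{singprop}{\bf (i)} and
\ref{atoms} therefore give
\begin{equation}\label{final}
\tau(h1_z)=d(z)\sum_{\ep\eta^{-1}=\delta}\Tr\bigl(h\,|\,\pi_{\eta\ep\zeta}(V)\bigr),
\qquad h\in\cA(V).
\end{equation}
By Proposition \ref{singprop}{\bf (ii)} and \eqref{final}, an element $h$ acts as
zero on all these spaces if and only if $\tau(h'h1_z)=0$ for all $h'\in\cA(V)$.
As $\tau$ is faithful, this means that $h1_z=0$. So $\cA(V)1_z$ is finite
dimensional, and
\begin{equation}\label{iso}
\cN(V)1_z=\cA(V)1_z\simeq\bigoplus_{\ep\eta^{-1}=\delta}
\End\bigl(\pi_{\eta\ep\zeta}(V)\bigr).
\end{equation}
Each summand is thus a $C^*$-algebra. This determines an inner product on
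$\pi_{\eta\ep\zeta}(V)$ up to a scalar. We fix it for one $V_0$ with
$\pi_{\eta\ep\zeta}(V_0)\neq0$. Applying \eqref{iso} to $V_0\oplus V\oplus V'$
then gives compatible inner products for all $V$. It also shows that the
resulting representations are normal, irreducible and mutually inequivalent.
Their formal degree is read off from \eqref{final}.

Conversely, let $\pi$ belong to the discrete series. By Schur's lemma the centre
acts on it by evaluation at a point $z$, and we may take any representative of
$Wz$ with $\log|z|$ dominant. Choose $V$ with $\pi(V)\neq0$. Normality gives
$\pi(1_z)=1$, so $1_z\neq0$. By Lemma \ref{singular} the point $z$ is regular,
and $c_z\neq0$ by Proposition \ref{atoms}. By \eqref{cu1} this forces
$z=\delta q^{-2\zeta}$, with $\delta=\ep\eta^{-1}$ for some $\ep,\eta\in I$ and
\[
\zeta\in\rho_\ep+\rho_\eta-\rho+P=\rho_\delta+P .
\]
Regularity of $z$ says that $(\eta,\ep,\zeta)$ is a discrete parameter. So
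\eqref{iso} applies, and $\pi$ is equivalent to one of the $\pi_{\eta\ep\zeta}$.

Finally, choose one representative $z$ with $\log|z|$ dominant in each regular
orbit. Since $z$ has trivial stabilizer, every $W$-orbit of discrete parameters
contains exactly one triple lying over a chosen representative. This gives the
bijection.
\end{proof}

Taking $\delta=1$ we obtain the $q$-analogue of Harish-Chandra's theorem.

\begin{cor}
For each $\lambda\in P_+$ there are exactly $|I|$ discrete series representations
with the infinitesimal character of $V_\lambda$. Their multiplicities of types
are those of the corresponding discrete series representations of $G_\ep$. Their
formal degree is $D(q^{-2\rho})$ times the quantum dimension of $V_\lambda$.
\end{cor}

\section{Examples}\label{sex}

For $SU(1,1)$ take $(\alpha,\alpha)=2$ and use the coordinate $t=t_1$. Then
$I=\{\pm i\}$ and $x=i$, and $B$ acts through the equatorial Podle\'s sphere. For
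the trivial type, \eqref{moments} and \eqref{nuL} give
\[
d\nu=\frac8\pi\,\sin\vartheta\sum_{n=1,3,5,\ldots}
\frac{\sin n\vartheta}{q^{-n}-q^{n}}\,d\vartheta,\qquad
t=e^{i\vartheta},\quad0\leq\vartheta\leq\pi .
\]
If $V$ is simple of dimension $m+1$, then $\nu$ has mass $(m+1-k)(q^{-k}-q^k)$ at
each of the points $t=\pm q^{-k}$, where $k=m-1,m-3,\ldots$ is positive. Each of
these points carries two discrete series representations, of formal degree
$q^{-k}-q^k$. The positive points correspond to the classical discrete series.
The negative points are the counterpart of the negative mass points in
\cite{KS1}, \cite{KS2}.

For $SU(m,n)$ the set $I$ consists, up to a common scalar factor, of the
sequences of $m$ plus signs and $n$ minus signs. The $W$-orbit of a pair
$(\ep,\eta)$ is determined by the number $2k$ of places in which the two
sequences differ, and then
\[
G_\ep\cap G_\eta\simeq S\bigl(U(m-k,n-k)\times U(k,k)\bigr),\qquad
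0\leq k\leq\min(m,n).
\]
By Theorem \ref{main} the discrete series of quantum $SU(m,n)$ is labelled by the
union of the discrete series of these groups. The value $k=0$ gives the classical
family, and there are $\min(m,n)$ families of strange series.

\end{document}
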